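# Screening of Columnar Disorder by Flux Lines: Rigorous Location of the Bose Glass to Entangled Liquid Boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study hard-core bosons on the square lattice in a random potential of width $\Delta$, the lattice model of flux lines with columnar pins. For weak disorder we prove that both of its phases exist in the thermodynamic limit, and we locate the boundary between them. At densities $\rho\le c\Delta^2|\ln\Delta|^{-3}$ the ground state is a Bose glass with summable phase correlations. At small densities $\rho\ge C\Delta^2|\ln\Delta|^{3}$ it is an entangled liquid with condensate fraction bounded below. The critical disorder therefore grows as $\sqrt\rho$, up to logarithms. This proves, at low fields, that adding vortices melts the Bose glass.

## I. Introduction

Columnar defects are among the strongest pinning centers for flux lines. The lines behave as world lines of planar bosons, and the defects as a static random potential [1]. Localized bosons describe a pinned Bose glass, and condensed bosons describe an entangled liquid [1,2].

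Nandgaonkar, Kanhere and Trivedi [3] diagonalized the hard-core version of this model on a $4\times4$ lattice. Below half filling their critical disorder $\Delta_c$ rose with the density. They attributed this to screening and conjectured that the glass temperature $T_{\rm BG}$ falls as vortices are added. Monte Carlo work supports the existence of the transition [4,5]. For dilute gases, heuristic arguments place it where the interaction energy reaches the Larkin energy [6], which in two dimensions suggests $\rho\sim\Delta^2$ up to logarithms.

Less has been proved. Reflection positivity gives condensation at half filling without disorder [7]. Results with disorder concern one dimension [8], or condensation at interaction strengths that vanish with the volume [9]. Condensation at fixed density was recently proved for dilute hard spheres in three dimensions, without disorder [10]. We know of no earlier proof of condensation for the model of Ref. [3] at any nonzero disorder.

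In this paper we establish both phases and the exponent of their boundary. The proof of condensation averages a change of measure over unpredictable paths and bounds its second moment. That method comes from Refs. [11–14]. The closest work is Ref. [10], which applies it to bosons by replacing trajectories along spatial routes that avoid bad cells. Spatial routes meet too often in two dimensions, so we delete a world line along a route directed in imaginary time. We must also treat a potential whose typical size $\Delta$ is much larger than the chemical potential, which is of order $\Delta^2$ up to logarithms near the boundary. The proof of localization combines an inequality of Simon–Lieb type [15,16] with multiscale analysis [17].

Section II defines the model. Section III A states the theorem and Section III B treats the glass. Sections III C and III D treat the liquid, and Section III E returns to flux lines.

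## II. The Model

On the torus $\Lambda=(\mathbb Z/L\mathbb Z)^2$ we take hard-core bosons with
$$H=\sum_{\langle xy\rangle}(a_x-a_y)^\dagger(a_x-a_y)+\sum_x(v_x-\mu)n_x .\tag{1}$$
The $v_x$ are independent and uniform on $[-\Delta/2,\Delta/2]$. This is the box-disorder model of Ref. [3], with unit hopping and a shifted chemical potential.

Let $E$ be the lowest energy over all particle numbers. The ground state $\psi$ is almost surely unique, and it is a nonnegative function of the set $S$ of occupied sites. With $\mathbb E$ the disorder average, the density and the condensate density are
$$\rho=\mathbb E\langle n_x\rangle,\qquad \rho_0=L^{-4}\sum_{x,y}\mathbb E\langle a_x^\dagger a_y\rangle .$$
The density is nondecreasing in $\mu$. We write $h=-\nabla^2+v-\mu$ and $N_f=\sum_xf_xn_x$, and $N(U)$ for the number of particles in $U$. Distances use the maximum norm.

**World lines.** Let $P_x$ be the law of the free walk generated by $\nabla^2$, and $p_t$ its kernel. For trajectories $\sigma$ of duration $t$ put
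$$m(d\sigma)=\sum_xP_x(d\sigma)\,e^{\int(\mu-v(\sigma_s))ds}.$$
A configuration $\omega$ is a set of trajectories no two of which meet, that is, occupy one site at one time. Configurations carry the measure $W=e^{tE}\sum_km^{\otimes k}/k!$.

Let $K_t[F](S,S')$ be the integral of $F\,dW$ over configurations leading from $S$ to $S'$. The Feynman–Kac formula gives
$$K_t:=K_t[1]=e^{-t(H-E)},\qquad \|K_t\|\le1\quad\text{in every number sector}.\tag{2}$$

**Insertion.** If a real function $F(z,S)$ vanishes for $z\in S$, then
$$0\le\sum_S\psi(S)^2\Big[\langle F(\cdot,S),hF(\cdot,S)\rangle+\tfrac12\sum_{S'\sim S}\|F(\cdot,S)-F(\cdot,S')\|^2\Big],\tag{3}$$
where $S'\sim S$ means that the sets differ by one hop. To see this, use $F\psi$ as a trial state with one extra, distinguishable particle. By Perron–Frobenius its energy is at least $E$. The eigenvalue equation for $\psi$ and the bound $2\psi(S)\psi(S')\le\psi(S)^2+\psi(S')^2$ then give (3).

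We also use standard facts about the planar walk [18]:

- the local central limit theorem;
- the expected range up to time $t\ge2$ is at most $Ct/\ln t$;
- the potential kernel has gradient $O(1/(1+|x|))$;
- effective resistances in a square of side $s\ge2$ are $O(\ln s)$.

## III. Results

### A. The Phase Boundary

**Theorem.** *There are absolute constants $c,C,\Delta_*,\rho_*>0$ such that the following holds for $0<\Delta\le\Delta_*$, $L\ge C/\Delta$ and every $\mu$.*

*(i) If $\rho\le c\Delta^2|\ln\Delta|^{-3}$, then for $x\ne y$*
$$\mathbb E\langle a_x^\dagger a_y\rangle\le C\Big(\frac{|\ln\Delta|}{\Delta\,|x-y|}\Big)^3 .$$

*(ii) If $C\Delta^2|\ln\Delta|^3\le\rho\le\rho_*$, then $\rho_0\ge c\rho$.*

*Both statements also hold with $1-\rho$ in place of $\rho$.*

The last sentence follows from the particle-hole map $v\to-v$, $\mu\to8-\mu$. In case (i), $\rho_0\to0$ as $L\to\infty$. So at small density, any critical disorder in $(0,\Delta_*]$ satisfies
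$$c\sqrt\rho\,|\ln\rho|^{-3/2}\le\Delta_c(\rho)\le C\sqrt\rho\,|\ln\rho|^{3/2}.\tag{4}$$

### B. The Bose Glass

**1. A switching inequality.** Let $H_B$ describe particles confined to $B$, with Dirichlet conditions. Put
$$G_B(x,y;s)=\frac{{\rm Tr}\,e^{-(\beta-s)H_B}a_y^\dagger e^{-sH_B}a_x}{{\rm Tr}\,e^{-\beta H_B}}\in[0,1],$$
extended periodically in $s$. For $x\in B\subset B'$ and $y\in B'\setminus B$,
$$G_{B'}(x,y;s)\le\sum_{\substack{u\in B,\ w\in B'\setminus B\\ u\sim w}}\int_0^\beta G_B(x,u;s')\,G_{B'}(w,y;s-s')\,ds'.\tag{5}$$
Inequalities of this type for dimers and the quantum XY model appear in Ref. [16]. We prove the version needed here.

Let $\mathsf M$ be a nonnegative matrix, and let $\mathsf M^{(p|q)}$ omit row $p$ and column $q$. For an index set $\mathsf I$ with $p\in\mathsf I$ and $q\notin\mathsf I$,
$${\rm per}\,\mathsf M^{(p|q)}\,{\rm per}\,\mathsf M_{\mathsf I}\le\sum_{u\in\mathsf I,\,w\notin\mathsf I}{\rm per}\,\mathsf M_{\mathsf I}^{(p|u)}\,\mathsf M_{wu}\,{\rm per}\,\mathsf M^{(w|q)}.$$
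Indeed, superpose a matching from each factor on the left. Follow the alternating path from row $p$ until an edge $(w,u)$ reaches a row $w\notin\mathsf I$. Remove that edge and exchange the two matchings along the rest of the path. The path can be recovered from the result, so this map is injective.

Now index $\mathsf M$ by $B'\times\mathbb Z/k\mathbb Z$, with $k$ large. Give it unit diagonal, and entries $(1-\beta h/k)_{xy}$ from $(x,j)$ to $(y,j+1)$. Then ${\rm per}\,\mathsf M={\rm Tr}(1-\beta H_{B'}/k+O(k^{-2}))^k$. Omitting a row and a column inserts $a$ and $a^\dagger$. Letting $k\to\infty$ gives (5).

Define
$$X_B(x,y)=\lim_{\beta\to\infty}\int_0^\beta G_B(x,y;s)\,ds,\qquad \Phi_B(x)=\sum_{u\in B,\ w\notin B,\ u\sim w}X_B(x,u).$$
Here $X_B(x,y)=\langle a_y^\dagger(H_B-E_B)^{-1}a_x\rangle_B+\langle a_x(H_B-E_B)^{-1}a_y^\dagger\rangle_B$. Thus $X_B\le2/{\rm gap}(B)$, where ${\rm gap}(B)$ is the least energy needed to add or remove a particle. For $y\notin B$, and for $B$ in the interior of $B'$, (5) gives
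$$\langle a_y^\dagger a_x\rangle\le\Phi_B(x),\qquad \Phi_{B'}(x)\le\Phi_B(x)\max_{{\rm dist}(w,B)=1}\Phi_{B'}(w).\tag{6}$$

**2. Small gaps are rare.** If ${\rm gap}(B)\le\eta$, the ground-state particle number at $\mu+2\eta$ exceeds that at $\mu-2\eta$. Changing $\mu$ by $4\eta$ is equivalent to shifting all the $v_x$. This shift changes their law by at most $4\eta|B|/\Delta$ in total variation. The particle number is at most $|B|$, so
$$\mathbb P({\rm gap}(B)\le\eta)\le4\eta|B|^2/\Delta.\tag{7}$$

**3. The initial scale.** In this subsection $\ell=\lceil1/\Delta\rceil$. For a square $Q$ of radius $\ell$, let $\lambda$ and $u$ be the lowest Dirichlet eigenvalue and normalized eigenfunction of $h$. Call $Q$ *deep* if $\lambda<-\ell^{-2}$.

Apply (3) to $F(z,S)=u(z)\min_{x\in S}j(x)$. Here $j$ rises with slope $1/\ell$ from $0$ on $Q$ to $1$ at radius $2\ell$, and an empty minimum is $1$. If $Q$ is deep, the mean number $\bar N$ within radius $3\ell$ obeys $0\le C\bar N-(1-\bar N)$. Therefore
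$$\mathbb P(Q\text{ deep})\le C\rho\ell^2 .$$
Under the hypothesis of (i) this forces $\mu\le\Delta$, since otherwise every square is deep.

Call $Q$ *resonant* if $\lambda<C_0\ell^{-2}$, with $C_0$ fixed below. Then $\|\nabla u\|^2\le2\Delta$. Tile $Q$ by squares of side about $\ell^{1/4}$. Except with probability $C\ell^2e^{-c\sqrt\ell}$, at least a quarter of each tile has $|v_x|\le\Delta/4$. The Poincaré inequality on the tiles then shows that these sites carry a fixed fraction of $\|u\|^2$.

It follows that the map
$$v_x\mapsto v_x-s(\Delta^2/4-v_x^2)/\Delta,\qquad s=C/\ell,$$
makes $Q$ deep if $C$ is large. This map preserves $[-\Delta/2,\Delta/2]$ and changes each one-site density by a factor $1+O(s)$. The joint density on $Q$ thus has third moment $(1+O(s^2))^{|Q|}\le C$. Hölder's inequality gives
$$\mathbb P(Q\text{ resonant})\le C(\rho\ell^2)^{2/3}+C\ell^2e^{-c\sqrt\ell}.\tag{8}$$

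Call a square $B$ of radius $r$ *good* if $\Phi_B(x)\le r^{-12}$ for all $x$ within $r/4$ of its center. Let $\pi(r)$ be the probability that it is not good.

Take $r_0$ to be a multiple of $4$ near $C\ell\ln\ell$, and cover $B$ by $O(\ln^2\ell)$ overlapping squares $Q$. If none is resonant, IMS localization gives $h_B\ge\ell^{-2}$, provided $C_0$ is a large absolute constant. The ground state of $H_B$ is then empty, and $X_B=h_B^{-1}$. The Combes–Thomas bound $h_B^{-1}(x,y)\le2\ell^2e^{-c|x-y|/\ell}$ shows that $B$ is good. By (8), $\pi(r_0)$ is as small as we wish if $c$ and $\Delta_*$ in the theorem are small.

**4. Induction.** Let $r'=200r$ with $r\ge r_0$, and let $B'$ have radius $r'$. Consider the annuli of half-width $10r$ at radii $100r$ and $150r$. Cover each by squares of radius $r$ centered on a grid of spacing $r/4$. The two families are independent.

By (7), the following hold except with probability $C\pi(r)^2+Cr'^{-4}$:

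- all the squares of one annulus are good;
- the concentric squares of radii $100r$, $150r$ and $r'$ have gap at least $r'^{-9}$, so that $\Phi\le Cr'^{10}$ on them.

Start within $r'/4$ of the center. Apply (6) once with a concentric square to reach the good annulus, and then three times with good squares. This gives $\Phi_{B'}\le Cr'^{20}r^{-36}\le r'^{-12}$. Hence
$$\pi(200r)\le C\pi(r)^2+C(200r)^{-4},$$
and by induction $\pi(r_k)\le(r_0/r_k)^3$ for $r_k=200^kr_0$.

Finally, use the first inequality of (6) with the largest $r_k<|x-y|$. When there is no such $r_k$, use $\langle a_x^\dagger a_y\rangle\le1$. This proves (i). ∎

### C. Local Structure of the Screened Gas

We choose constants in this order: large $M$, large $R$, small $\varepsilon$ and $p$, and a small power of two $\delta$. We then take $\mu>0$ small. Let $\ell$ now be the power of $4$ with $M\le\mu\ell^2<16M$, and put
$$\nu=\ln\ell,\qquad D=4R\ell .$$
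We assume
$$\Delta^2\le c_1/(\ell^2\nu^2),\tag{9}$$
where $c_1$ is small depending on $R$. The symbol $o(1)$ refers to $\ell\to\infty$.

A *cell* $i\in\mathbb Z^2$ consists of four squares centered at $Di$:

| Square | Radius |
|---|---|
| core $\mathsf C_i$ | $\ell$ |
| pen $\mathsf P_i$ | $R\ell$ |
| box $\mathsf B_i$ | $3D$ |
| outer box $\mathsf B_i^+$ | $4D$ |

Let $\phi$ be the convolution of $v1_{\mathsf B_i^+}$ with the potential kernel, so that $\nabla^2\phi=v$ on $\mathsf B_i^+$. Call $i$ *regular* if $|\nabla\phi|\le1/D$ on all bonds touching $\mathsf B_i^+$. Hoeffding's inequality and (9) give
$$\mathbb P(i\text{ irregular})\le CD^2e^{-c/(\Delta^2D^2\ln D)}\le\ell^{-3}.\tag{10}$$
The constants in Lemmas 1–3 do not depend on $R$.

**Lemma 1.** *Restrict functions and trajectories to a regular outer box, and let $1\le t\le\ell^2$.*

*(a) $|\sum vf^2|\le\frac12\|\nabla f\|^2+C\ell^{-2}\|f\|^2$.*

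*(b) Give free trajectories the weight $e^{\kappa\int(\mu-v)}$, with $|\kappa|\le2$. Those from a given site with displacement at least $r\ge0$ have total weight at most $Ce^{-r/\sqrt t}$.*

*(c) For $|\kappa|\le1$, the weighted kernel $k_t^\kappa(x,y)$ is at most $C/t$.*

*Proof.* Part (a) follows by summation by parts. For (b), take $|\lambda|\le t^{-1/2}$ and $u=e^{\kappa\phi+\lambda\cdot x}$. Then $(\nabla^2-\kappa v)u\le Cu/t$, and the oscillation of $\phi$ is bounded. This bounds the exponential moment of the displacement. For (c), Cauchy–Schwarz gives $\sum_zk_{t/2}^\kappa(x,z)^2\le\sum_zk^{2\kappa}_{t/2}(x,z)p_{t/2}(x,z)\le C/t$. Now use the semigroup property. ∎

**Lemma 2.** *Let $|w|\le\mu/2$, and consider a nonnegative ground state of $H-N_w$. Let $Q$ be a square of radius $\ell/2$ whose concentric square of radius $2\ell$ lies in a regular outer box. Then $8\nu\le\langle N(Q)\rangle\le C\nu$.*

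*Proof.* For the lower bound, apply (3) to $H-N_w$ with a trial function of Dyson's nearest-neighbor form [19]:
$$F(z,S)=u(z)\min_{x\in S}j(z-x),\qquad j(x)=\min\{1,2\ln(1+|x|)/\nu\}.$$
Here $u$ is a normalized bump of radius $\ell/4$ centered in $Q$. Since $\|\nabla j\|^2\le C/\nu$, Lemma 1(a) gives
$$0\le C\ell^{-2}\big(1+\langle N(Q)\rangle/\nu\big)-\tfrac\mu2\big(1-C\langle N(Q)\rangle/\ell\big),$$
with $C$ independent of $M$. For large $M$ this excludes $\langle N(Q)\rangle\le8\nu$.

For the upper bound, let $\bar N(r)$ be the mean number within radius $r$, and take $r<r'\le\ell$. Let $\chi$ be a cutoff between these radii. Put $\varphi_S(x)=\psi(S\cup x)1_{x\notin S}$, where $\psi$ is the perturbed ground state. Multiply the eigenvalue equation by $\chi(x)^2\varphi_S(x)$ and sum. The part of the Hamiltonian that acts on $S$ is at least the ground energy, so
$$\sum_S\langle\chi^2\varphi_S,(h-w)\varphi_S\rangle\le0 .$$
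With Lemma 1(a), this yields $\sum_S\|\nabla(\chi\varphi_S)\|^2\le C(r'-r)^{-2}\bar N(r')$.

Tile the plane by squares of side $s=\lfloor c(r'-r)/\sqrt\nu\rfloor$. On a tile containing a point of $S$, the function $f=\chi\varphi_S$ vanishes somewhere. The resistance bound gives $\sum f^2\le Cs^2\nu\sum|\nabla f|^2$ on that tile. For small $c$, particles sharing a tile therefore contribute at most $\bar N(r')/2$ to $\bar N(r)$. The other particles number at most one per tile. Thus
$$\bar N(r)\le\tfrac12\bar N(r')+C\nu\ell^2/(r'-r)^2,$$
which is trivial when $s=0$. Iterate along $r_j=\ell(1-2^{-1-j/4})$. ∎

Together with (10), Lemma 2 gives
$$c\nu/\ell^2\le\rho\le C\nu/\ell^2.\tag{11}$$

**Lemma 3.** *Let $t\le\ell^2$. Let $U$ be a union of disjoint squares of radii between $\ell$ and $3D+\ell$, centered at regular cells. Let $0\le f\le1$ equal $1$ on $U$, vanish beyond distance $\ell$ from $U$, and have gradient $O(1/\ell)$.*

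*(a) For $0\le s\le t/\ell^2$, $\|e^{sN_f}K_t\|\le e^{Cs\nu|U|/\ell^2}$.*

*(b) For a set $A$ of regular cells, $\|1[N(\mathsf C_i)<6\nu\ \forall i\in A]\,K_{\ell^2}\|\le e^{-c\nu|A|}$.*

*(c) Let $g\ge0$ be a function of one trajectory, and put $G(x,y)=\int_{x\to y}g\,dm$. If $G$ is supported in $U\times U$, with row and column sums at most $\gamma\le t/(2\ell^2)$, then*
$$\Big\|K_t\Big[\prod_{\sigma\in\omega}(1+g(\sigma))\Big]\Big\|\le e^{C\gamma\nu|U|/\ell^2}.$$
*Without these conditions on $G$, the norm is at most $\exp\int g\,dm$.*

*Proof.* Differentiate $\|e^{(su/t)N_f}K_u\Phi\|^2$ in $u$. Conjugation by $e^{\theta N_f}$ multiplies the symmetric part of each hopping term by $\cosh(\theta\nabla f)$. Also, $a_x^\dagger a_y+a_y^\dagger a_x\le n_x+n_y$. Hence, for either sign of $s$,
$$\|e^{sN_f}K_t\|\le\exp\Big(t\int_0^1\langle N_w\rangle_\lambda\,d\lambda\Big),\qquad w_x=\frac stf_x+s^2\sum_{y\sim x}(f_x-f_y)^2 .$$
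Here $\langle\cdot\rangle_\lambda$ is the ground state of $H-\lambda N_w$. For large $M$ we have $|w|\le\mu/2$, so Lemma 2 gives (a).

For (b), use instead a cutoff $f$ supported in the cores and equal to $1$ within radius $\ell/2$. Lemma 2 gives $\|e^{-sN_f}K_{\ell^2}\|\le e^{-(8s-Cs^2)\nu|A|}$. Choose $s>0$ small.

For (c), expand the product and drop all avoidance constraints on the selected trajectories. The kernel is then bounded entrywise by
$$\sum_k\frac1{k!}\sum_{\mathbf x,\mathbf y}\prod_{j=1}^kG(x_j,y_j)\;a^\dagger_{x_1}\cdots a^\dagger_{x_k}K_t\,a_{y_1}\cdots a_{y_k}.$$
The last assertion follows from $\|a_x\|\le1$. For the first, apply the Schur test to $G$, and (a) with $s=\gamma$ to each factor $K_{t/2}$. It remains to note that
$$\sum_k\frac{\gamma^k}{k!}\sum_{\mathbf x\in U^k}\|e^{-\gamma N(U)}a_{x_1}\cdots a_{x_k}\Phi\|^2=\langle\Phi,(\gamma+e^{-2\gamma})^{N(U)}\Phi\rangle\le\|\Phi\|^2.\qquad∎$$

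**Sound cells.** A *block* is a time interval of length $\ell^2$, and a *segment* is a trajectory over one block. Put $\tau=\delta\ell^2$ and $s_\pm=\ell^2/2\pm\tau$. A segment that starts or ends in $\mathsf C_i$ is *tame* for $i$ if it stays in $\mathsf P_i$, and *wild* otherwise.

For $y\in\mathsf P_i$, choose $u$ uniformly in the $25$ cores $\mathsf C_j$ with $|j-i|\le2$. The forward *trial path* is the free bridge from $y$ at time $s_-$ to $u$ at time $\ell^2/2$. The backward trial path joins $u$ at time $\ell^2/2$ to $y$ at time $s_+$. A trial path *fails* if it leaves $\mathsf B_i$ or meets the given configuration.

The *risk* of a tame segment $\sigma$ is the sum of two failure probabilities in $\omega\setminus\sigma$: the forward one at $\sigma(s_-)$ and the backward one at $\sigma(s_+)$.

Cell $i$ is *sound* in a block if:

1. at both ends of the block, $N(\mathsf C_i)\ge5\nu$ and $N(\mathsf B_i)\le C_1\nu$;
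2. it has at most $2\nu$ wild segments;
3. the risks of its tame segments sum to at most $2\varepsilon^2\nu$.

It is *suspect* if it violates the stronger conditions in which $5\nu$, $2\nu$ and $2\varepsilon^2\nu$ become $6\nu$, $\nu$ and $\varepsilon^2\nu$. These notions depend only on what happens inside $\mathsf B_i$.

**Proposition 4.** *For suitable $R$ and $C_1$, and any $\varepsilon,p>0$, there is $\delta$ such that for large $\ell$ and every set $A$ of regular cells,*
$$\|K_{\ell^2}[\text{all }i\in A\text{ are suspect}]\|\le p^{|A|}.$$
*Also, any given $k$ cells are all irregular with probability at most $p^k$.*

*Proof.* Keeping one residue class modulo $9$ makes the outer boxes disjoint and retains at least $|A|/81$ cells. The last claim then follows from (10).

There are finitely many kinds of violation. Sum over their assignments to the cells and keep the most frequent kind. It thus suffices to bound each kind separately by $q^{|A|}$, with $q$ arbitrarily small. Lemma 3(a,b) does this for the particle numbers, with $C_1=CR^2$.

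*Fast pieces.* Divide the block into windows of length $t_*=\sqrt\ell$. The piece of a segment in one window is *fast* if it makes more than $10t_*$ jumps. On any such window $e^{\int(\mu-v)}\le2$.

A piece with $J$ jumps touches at most $C(1+J/\ell)$ boxes. On fast pieces put $g=e^{\nu k}-1$, where $k$ is the number of boxes of $A$ touched, and put $g=0$ otherwise. The Poisson tail of $J$ gives $\int g\,dm\le|A|e^{-ct_*}$. By Lemma 3(c), the event that fast pieces touch every box of $A$ has norm at most $(Ce^{-\nu})^{|A|}$.

*Wild segments.* Suppose that no fast piece touches $\mathsf B_i$. A wild segment starting in $\mathsf C_i$ moves by at least $R\ell/2$ before the window in which it first leaves $\mathsf P_i$. Split the preceding time into dyadic intervals of distinct lengths $2^{-j}\ell^2\ge t_*$. On one of them the segment stays in $\mathsf P_i$ and moves by at least $cR\ell2^{-j/4}$. The same holds in reverse time for segments ending in $\mathsf C_i$.

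Let $Y_j$ count such pieces of level $j$ in all the cells of $A$. The number of wild segments is at most $\sum_jY_j$. Put $\lambda_j=2^{j/8}/(1-2^{-1/8})$, so that $\sum_j\lambda_j^{-1}=1$. By Lemma 1(b), Lemma 3(c) applies to $e^{\lambda_jY_j}$ in each of the $2^j$ intervals, with $\gamma_j=Ce^{\lambda_j-cR2^{j/4}}$. Hölder's inequality gives
$$\|K_{\ell^2}[e^{\sum_jY_j}]\|\le\exp\Big(CR^2\nu|A|\sum_j2^j\gamma_j\Big)\le e^{\nu|A|/2}$$
for large $R$. More than $\nu$ wild segments in every cell therefore has norm at most $e^{-\nu|A|/2}$. We now fix $R$, and allow constants to depend on it.

*Average failure probability.* Let $\bar r_i(\omega)$ be the sum of the two failure probabilities, averaged over $y\in\mathsf P_i$. By the reflection principle and the local limit theorem, leaving $\mathsf B_i$ contributes at most $\delta$, for small $\delta$ and large $\ell$.

Fix the displacement $d=u-y$, with $|d|\le3D$, and sum over $y$. The average probability of meeting a piece $\sigma$ in its window is at most
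$$C\ell^{-2}\max_dE\,|{\rm range}(\sigma-\text{bridge})| .$$
In one window, the bridge increments have density $p_{\tau-t_*}(d-z)/p_\tau(d)$ relative to the free walk, where $z$ is the total increment. This density is at most $C(\delta)$, and for large $\ell$ it is at most $2$ when $|z|\le10t_*$. So for a piece that is not fast, the meeting probability is at most
$$e(\sigma)=C\ell^{-2}\big(1+E\,|{\rm range}(\sigma-\text{free walk})|\big).$$

We have $e(\sigma)\le Ct_*/\ell^2$. The range bound shows that the row and column sums of $e$ are at most $Ct_*/(\nu\ell^2)$. Apply Lemma 3(c) in each of the $2\tau/t_*$ windows, with $g=\exp(c\nu e)-1$ on non-fast pieces touching the boxes. The exponential moment of $c\nu\sum e$ has norm at most $e^{C\delta\nu|A|}$.

Together with the bound on fast pieces, this shows that the event $\{\bar r_i>C_2\delta\ \forall i\in A\}$ has norm $o(1)^{|A|}$, with $C_2$ independent of $\delta$. Since $\bar r_i\le C_2\delta+2\cdot1[\bar r_i>C_2\delta]$,
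$$\Big\|K_{\ell^2}\Big[\prod_{i\in A}\bar r_i\Big]\Big\|\le(C_2\delta+o(1))^{|A|}.\tag{12}$$

*Risk.* We may assume $N(\mathsf B_i)\le C_1\nu$ at both ends. Bound the indicator of excessive risk by the total risk divided by $\varepsilon^2\nu$. Expanding the product over cells selects one tame segment in each cell. Drop its avoidance constraints.

By Lemma 1(c), the weight of this segment with prescribed start, end and position at $s_\pm$ is at most $C\ell^{-4}$. Summing over that position produces $|\mathsf P_i|\,\bar r_i$, evaluated on the remaining segments. The sums over start and end produce $\sum_{x\in\mathsf P_i}a_x$ and its adjoint. On the allowed states each has norm at most $C\ell\sqrt\nu$. By (12), the total is at most $(C\delta/\varepsilon^2)^{|A|}$. Choose $\delta$ small. ∎

### D. The Entangled Liquid

We now show that one world line can be deleted over a time of order $L\ell$ at bounded cost. Take $n=\lfloor L/(20D)\rfloor$ consecutive blocks, with time slices $k=0,\dots,n$. All cells used below then fit in the torus without wrapping. The ground-state law of the world lines is $\psi(S_0)\psi(S_n)\prod_kW(d\omega_k)$.

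**1. Random guides.** Following Ref. [12], take $u_{j,l}$ independent and uniform on $[-1,1]^2$, and put
$$\zeta_k=c_0\sum_{l=0}^{k-1}\sum_{j\ge0}2^{-j/4}u_{j,\lfloor l/2^j\rfloor},$$
with $c_0$ so small that increments are at most $1/4$. Fix $\alpha\in[\frac54,\frac74]\times[-\frac12,\frac12]$ with $n\alpha\in\mathbb Z^2$. The *guide* is
$$\Gamma_k=\lfloor k\alpha+\zeta_{\min(k,n-k)}\rfloor .$$
Its first coordinate increases by $1$ or $2$ at each step, and its second changes by at most $1$.

For two independent guides let $d_k=|\Gamma_k-\Gamma_k'|$, so that $|d_{k+1}-d_k|\le2$. Given the variables used up to time $k$, the point $\zeta_{k+l}$ contains an independent term uniform on a square of side at least $cl^{3/4}$. The conditional mean of $e^{-|\zeta_{k+l}-\zeta'_{k+l}|}$ is thus at most $Cl^{-3/2}$, which is summable. Expanding the exponential in ordered times (Khas'minskii's argument) gives an absolute $\varepsilon_0>0$ such that
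$$E\exp\Big(\varepsilon_0\sum_ke^{-d_k}\Big)\le2.\tag{13}$$

**2. Detours.** We use Lipschitz percolation [20]. For $0\le j\le n+1$, the site $(k,j)$ denotes the cell $\Gamma_k+(0,j)$ at slice $k$. It is *open* if the cell is regular and is sound in the adjacent blocks. An *admissible height* is a sequence of integers $f_k\ge0$ with $f_0=f_n=0$, $|f_{k+1}-f_k|\le1$, and every $(k,f_k)$ open.

A *dual path* starts at height $0$. It may step up from a closed site, or step from any $(k,j)$ with $j\ge1$ to $(k\pm1,j-1)$. Every admissible height dominates all dual paths. If no dual path reaches $(0,1)$ or $(n,1)$, the greatest reachable heights form an admissible height, which is therefore the least one.

A self-avoiding dual path with $u$ upward steps has at most $2u$ steps and uses $u$ closed sites. To reach $(0,1)$ it must start in one of the first $u$ columns, and similarly for $(n,1)$. By Proposition 4, the averaged probability that no admissible height exists is at most $2\sum_{u\ge1}u\,4^{2u}(3p)^u\le1/2$.

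**3. The deletion move.** Let $f$ be the least admissible height, and put $i_k=\Gamma_k+(0,f_k)$. If there is none, discard the configuration.

Call a particle of $S_k\cap\mathsf C_{i_k}$ *tame* if its adjacent segments are tame. Call it *nice* if each of them also has risk at most $\varepsilon$. By soundness there are at least $\nu$ tame particles, and a fraction at least $1-4\varepsilon$ of them are nice. At each slice choose a nice particle $z_k$ uniformly.

In block $k$, let $\eta$ be the segment starting at $z_k$, and $\sigma$ the segment ending at $z_{k+1}$. They lie in different pens. Choose $u$ uniformly in $\mathsf C_{i_k}$, and let $\theta$ consist of free bridges from $\sigma(s_-)$ to $u$ and from $u$ to $\eta(s_+)$. Condition on neither half failing, as a trial path of $\sigma$ and of $\eta$ respectively. This event has probability at least $1-50\varepsilon$.

Replace $\eta$ and $\sigma$ by the single segment $\hat\theta$ that follows $\sigma$, then $\theta$, then $\eta$. The output $\omega^\circ$ is a valid configuration, with slices $S_k^\circ=S_k\setminus z_k$.

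Put $\Psi_k=\sum_{x\in\mathsf C_{\Gamma_k}}a_x\psi$ for $k=0,n$. On outputs define the measure
$$\mathcal W=\Psi_0(S_0^\circ)\Psi_n(S_n^\circ)\prod_kW(d\omega_k^\circ),$$
whose mass is $Z=\langle\Psi_n,K_{n\ell^2}\Psi_0\rangle$. The law of the output, averaged over guides, has a density $q$ with respect to $\mathcal W$. By Step 2 and Cauchy–Schwarz,
$$\tfrac14\le\mathbb EZ\cdot\mathbb E\!\int q^2\,d\mathcal W.\tag{14}$$
We shall prove that
$$\mathbb E\!\int q^2\,d\mathcal W\le\frac C{\ell^2\nu}.\tag{15}$$

The density $q$ is a sum over ways to undo the move. In each block one selects $\hat\theta\in\omega^\circ$, and integrates the deleted parts of $\eta$ and $\sigma$ against $m$. The integrand contains the probabilities of choosing the $z_k$, the density of $\theta$ relative to $m$, and the boundary factors $\psi(S_k^\circ\cup z_k)/\Psi_k(S_k^\circ)$ for $k=0,n$. Before conditioning, the law of $\theta$ obeys
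$$\Pi(d\theta\mid y,y')\le C(\delta)\,\ell^2\,P_y(d\theta;\ \theta\text{ ends at }y').\tag{16}$$

**4. Two replicas.** Write $q^2$ as an integral over two independent ways to undo the same output. Call their inputs $\omega$ and $\omega'$, and use primes for the second replica.

Partition the slices into *stretches*. These are the maximal intervals on which $f+f'>0$, and the single slices where $f=f'=0$. Call a stretch $I$ *close* if $\min_Id\le20+|I|$. Let $\mathcal J$ be the union of the close stretches. A *contact block* has both of its slices in $\mathcal J$.

On $I$ we have $f,f'\le|I|$. Hence, in a block that is not a contact block, one replica changes nothing in the boxes at or below the height of the other.

Call a contact block *exceptional* if it is the first or last block, or if one of the following holds.

- **(I)** $\hat\theta=\hat\theta'$.
- **(II)** $\hat\theta\ne\hat\theta'$, and one of $\eta,\sigma$ meets one of $\eta',\sigma'$.
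- **(III)** Neither (I) nor (II) holds, and some regular cell $i$ has these two properties. First, $|S^\circ\cap\mathsf B_i|\le C_1\nu$ at both ends. Second, the probabilities that the trial paths of its untouched tame segments meet $\theta$ or $\theta'$ inside $\mathsf B_i$ sum to more than $\varepsilon^2\nu/2$.

All other blocks are *ordinary*. In an ordinary block, undoing both moves gives a valid configuration
$$\omega^+=(\omega^\circ\setminus\{\hat\theta,\hat\theta'\})\cup\{\eta,\sigma,\eta',\sigma'\}.$$
Since $W$ is a restricted product measure, summing over a selected segment is the same as integrating it against $m$. Apply this to $\hat\theta,\hat\theta'$, and in reverse to the four restored segments. The measure in an ordinary block becomes $W(d\omega^+)$ times the laws of $\theta$ and $\theta'$.

We need three facts.

*(a) A regular cell at or below its replica's height that is unsound in an ordinary block is suspect for $\omega^+$.* Outside contact blocks nothing changes in its box. In a contact block, $\omega$ has one particle fewer than $\omega^+$ at each slice, and at most one more wild segment. If its particle number is too large, so is that of $\omega^+$. Otherwise, since (III) fails, its total risk exceeds that in $\omega^+$ by at most $\varepsilon^2\nu/2+6$.

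*(b) Given $\mathcal J$, the heights on $\mathcal J$, and $\omega^+$, there is at most one possibility for $f$ and $f'$ outside $\mathcal J$.* Suppose $f$ and $\tilde f$ both occur. Outside $\mathcal J$, the sites at or below either height have the same status as in $\omega^+$. Thus $\min(f,\tilde f)$ is admissible for both inputs, and minimality gives $f=\tilde f$.

*(c) The random choices cost at most $(1+C\varepsilon)^{|\mathcal J|}$, with $C$ absolute.* This refers to $\theta,\theta'$ in ordinary blocks, and to $z_k,z_k'$ at slices touching no exceptional block. Outside $\mathcal J$ and the contact blocks, their laws are normalized laws determined by $\omega^+$ and the other choices. They integrate to at most $1$.

In a contact block, the law of $\theta$ is at most $(1-50\varepsilon)^{-1}\Pi$. At a slice in $\mathcal J$, the numbers of tame particles in $\omega$ and $\omega^+$ differ by at most $4$. The law of $z_k$ is therefore at most $1+C\varepsilon$ times the uniform law on the tame particles of $\omega^+$.

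**5. Witnesses for detours.** Let $I$ be a close stretch with $f+f'>0$. One replica, say the first, has positive height on at least half of $I$. Each such site $(k,f_k)$ is reached by a self-avoiding dual path that stays above height $0$ after its first step.

The columns of this path form a subinterval of $I$, no longer than its number of upward steps. Any finite family of intervals has a disjoint subfamily covering half of its union. We obtain paths with disjoint columns that use $u\ge|I|/4$ closed sites in total. Call these sites *witnesses*.

Assign a reason to each witness: it is irregular, or it is regular and unsound in a specified adjacent block. Given $I$ and $u$, there are at most $C^u$ choices of paths and reasons, with $C$ absolute. Each cell occurs at most twice among all the witnesses, because the first coordinate of a guide is strictly increasing.

Now fix the guides, $\mathcal J$, the heights on $\mathcal J$, the exceptional blocks, and the witnesses with their reasons. By Step 4, what remains is a product of block operators. An ordinary block containing $k$ distinct witnesses has norm at most $p^k$, by (a) and Proposition 4.

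**6. Exceptional blocks.** From now on constants may depend on $\varepsilon,p,\delta$, unless they are called absolute.

At a slice touching an exceptional block, keep $(S^\circ,z,z')$ as the state variables, with the $\ell^2$ norm. The probability of choosing $z$ and $z'$ is at most $4/\nu^2$. The passage to an ordinary block is the map $\Phi\mapsto\Phi(S^\circ\cup z\cup z')$. Soundness bounds the particle numbers, so this map has norm at most $C\nu$.

In the exceptional block, drop the avoidance constraints on $\hat\theta,\hat\theta'$ and on the restored segments. Keep only the witnesses at distance more than $20$ from $i_k$ and $i_k'$. Their status is determined by the remaining segments, and only a bounded number of witnesses is lost.

The block operator is then bounded entrywise by sums of the form
$$\sum G(\mathbf x,z,z';\mathbf y,z_1,z_1')\;a^\dagger_{x_1}\cdots a^\dagger_{x_b}\,K_{\ell^2}[\text{kept witnesses}]\,a_{y_1}\cdots a_{y_b}\otimes|z,z'\rangle\langle z_1,z_1'| .$$
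Here $b$ segments of $\omega^\circ$ have been dropped. Every spatial variable ranges over a pen that holds at most $C_1\nu$ particles of $S^\circ$. The norm is therefore at most
$$(C\nu)^b\,\|G\|_{\rm HS}\,\|K_{\ell^2}[\text{kept witnesses}]\| .$$
We estimate $G$ in the three cases.

*(I).* Here $b=1$. Six pieces join the six variables to the two ends of $\theta$, and each has weight at most $C\ell^{-2}$. The shared path $\theta$ is integrated against $m$ with the product of its two densities. By (16) and Lemma 1(c) with $\kappa=-1$, this gives at most $C\ell^2$. Summing over the ends of $\theta$ gives $C\ell^4$. So $G\le C\ell^{-6}$ and $\|G\|_{\rm HS}\le C$.

*(II).* Here $b=2$. After $\theta$ and $\theta'$ are integrated, $G$ is the weight of four segments with a collision, and $G\le C\ell^{-8}$. For two free walks started anywhere in their pens, the range bound gives total meeting weight at most $C\ell^4/\nu$. Cauchy–Schwarz and Lemma 1(b) with $\kappa=2$ restore the potential. They give $\sum G\le C\ell^8\nu^{-1/2}$, and so $\|G\|_{\rm HS}\le C\nu^{-1/4}$.

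*(III).* Only a bounded number of cells can contribute. Bound the indicator by $2/(\varepsilon^2\nu)$ times the sum of meeting probabilities, and drop the selected tame segment as well. Now $b=3$ and $G\le C\ell^{-10}$. Its trial path has bounded density relative to the free walk. Lemma 1(b), (16) and the range bound give $\sum G\le C\ell^{10}/\nu$. So $\|G\|_{\rm HS}\le C\nu^{-1/2}$, in addition to the prefactor $C/\nu$.

In all three cases the norm is at most $C\nu^{2-1/4}p^k$, where $k$ counts the distinct witnesses of the block before any are discarded. An interior run of $b$ exceptional blocks has $b+1$ slices and two passages to ordinary blocks. Apart from the witness factors, it contributes at most $(C\nu^{-1/4})^b$.

For the first and last blocks, use only the pointwise bounds $G\le C\ell^{-6}$ and $G\le C\ell^{-8}$, according to whether $\hat\theta=\hat\theta'$. These give norm at most $C\nu^2p^k$ and do not depend on $z,z'$. We may therefore replace the boundary vector
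$$\psi(S^\circ\cup z)\,\psi(S^\circ\cup z')/\Psi_0(S^\circ)$$
by its average over $z,z'\in\mathsf C_0$, which is $\Psi_0/|\mathsf C_0|^2$. On the allowed states $\|\Psi_0\|\le C\ell\sqrt\nu$, so this average has norm at most $C\sqrt\nu/\ell$. The same holds at slice $n$. Counting slices and passages as before, the two ends together contribute $C/(\ell^2\nu)$.

**7. Summation.** Average the irregular witnesses over the disorder, using Proposition 4. Since each cell occurs at most twice, every witness contributes at most $p^{1/2}$. The sum over exceptional blocks costs $(1+o(1))^{|\mathcal J|}$.

A nontrivial close stretch $I$ has at most $9^{|I|}$ pairs of heights. Its total weight is thus at most $(Cp^{1/8})^{|I|}$, with $C$ absolute. The remaining slices of $\mathcal J$ are exactly those with $d_k\le21$. Consequently
$$\mathbb E\!\int q^2d\mathcal W\le\frac{C'}{\ell^2\nu}\,E\Big[(1+C\varepsilon)^{\#\{k:\,d_k\le21\}}\prod_{I:\ \min_Id\le20+|I|}\big(1+(Cp^{1/8})^{|I|}\big)\Big].$$

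An interval in this product with left end $k$ satisfies $d_k\le20+3|I|$. For small $p$, the bracket is therefore at most
$$\exp\Big(C(\varepsilon+p^{1/8})\sum_ke^{-d_k}\Big),$$
again with $C$ absolute. Choose $\varepsilon$ and $p$ so that (13) applies. This proves (15), and (14) gives $\mathbb EZ\ge c\ell^2\nu$.

**8. Condensation.** Put $\mathcal G(y)=\mathbb E\langle a_y^\dagger K_{n\ell^2}a_0\rangle\ge0$. By translation invariance, the bound on $\mathbb EZ$ implies
$$\sum_{|y-Dn\alpha|\le2\ell}\mathcal G(y)\ge c\nu .$$
There are at least $cn^2$ choices of $\alpha$, and the corresponding squares are disjoint. By (2) and (11),
$$\rho_0\ge L^{-2}\sum_y\mathcal G(y)\ge c\nu/\ell^2\ge c\rho .$$

This holds for $\mu_1\le\mu\le\mu_*$. Here $\mu_*$ is a small absolute constant, and $\mu_1=C\Delta^2\ln^2\Delta$ ensures (9). By (11), the density at $\mu_1$ is at most $C\Delta^2|\ln\Delta|^3$, and the density at $\mu_*$ exceeds a positive constant $\rho_*$. Monotonicity of the density in $\mu$ completes the proof of (ii). ∎

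### E. Implications for Flux Lines

Fix a small disorder strength and add vortices. The theorem shows that the system starts as a glass and becomes an entangled liquid at a density $\Delta^2$, up to logarithms. A second glass appears near complete filling. These are the two ends of the re-entrant diagram found numerically in Ref. [3].

In the usual correspondence [1], the hopping is $t\propto T^2/\tilde\epsilon_1$, where $T$ is the temperature and $\tilde\epsilon_1$ the line tension. Also, $\rho$ is proportional to the induction $B$. Equation (4) bounds $\Delta_c/t$, so within this model
$$T_{\rm BG}\propto B^{-1/4}$$
at low fields, up to logarithms. This establishes the decrease conjectured in Ref. [3] and gives its exponent. The same power appears in the crossover field $B\propto T^{-4}$ estimated by Nelson and Vinokur [1].

The results concern disorder averages in grand-canonical ground states. They distinguish the phases by the one-body density matrix, and we have not proved a bound on the tilt modulus. We also do not treat intermediate fillings, or show that there is only one transition inside the window (4).
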